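\documentclass[oneside,12pt]{amsart}

\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\TSC}{\operatorname{TSC}}
\newcommand{\ra}{\rightarrow}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Topology of total separable closures]
      {Total separable closures are determined by their topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the absolute integral closure of a projective variety of dimension
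at least two, over an arbitrary field, is determined by its Zariski topology:
every homeomorphism between two such schemes comes from an isomorphism,
which is unique up to Frobenius. Over uncountable fields this holds for
all varieties of dimension at least two, and for their normalizations in
arbitrary normal extensions of the function field. The proof recovers pencils from the topology,
confines their fibers to a single finite covering, and then reconstructs the ground field.
As an application, we identify absolute Galois groups with groups of homeomorphisms.
In contrast, for quasiprojective surfaces over countable fields the
specialization order on the closure depends neither on the surface nor on the field.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

An integral scheme $X_0$ has a \emph{total separable closure} $\TSC(X_0)$ and an
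\emph{absolute integral closure} $X_0^+$, obtained by normalizing $X_0$ in a separable or an
algebraic closure of its function field. The second is the perfection of the first,
so they have the same underlying topological space. We ask how much of the scheme this space remembers.

At first sight it remembers very little. Artin \cite{Artin 1971} showed for affine $X_0$
that two irreducible closed subsets of $X_0^+$ meet in an irreducible or empty set,
and that such subsets never form polygons. Schr\"oer extended the first property to separated schemes
(\cite{Schroeer 2017a}, \cite{Schroeer 2017b}). These degeneracies are the basis for their comparison
of \v{C}ech and sheaf cohomology. Moreover, if $X_0$ is a variety, no proper irreducible closed subset of $X_0^+$
is constructible, and the usual ways to extract degrees and intersection numbers
from the topology are unavailable. Our main result says that nevertheless nothing is lost:

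\begin{maintheorem}{\bf (See Theorem \ref{main})}
Let $X_0$ and $Y_0$ be varieties of dimension at least two over arbitrary fields.
Suppose that both are projective, or that the ground field of $X_0$ is uncountable.
Then every homeomorphism $X_0^+\ra Y_0^+$ is induced by an isomorphism of schemes.
This isomorphism is unique in characteristic zero, and unique up to powers of Frobenius in characteristic $p>0$.
\end{maintheorem}

For example, the bare space $\Spec(\CC[s,t]^+)$ determines the ring $\CC[s,t]^+$.
The \'etale and Zariski topoi of $X_0^+$ coincide (\cite{Schroeer 2017a}, Section 2),
so the theorem is also an analogue of Voevodsky's reconstruction of schemes from their
\'etale topoi \cite{Voevodsky 1991}, in a situation where no Galois group is left.

The closest earlier results concern noetherian schemes. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS 2023}
proved that the Zariski topology determines normal projective varieties in characteristic zero,
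if the dimension is at least four, or at least three over finitely generated fields, or at least two over uncountable fields.
Castle and O'Gorman \cite{Castle; OGorman 2026} recently extended this to quasiprojective varieties
over uncountable algebraically closed fields of any characteristic.
These results do not apply here, because a homeomorphism of closures is not assumed to respect any finite covering.
Over uncountable fields we in fact treat the normalization in an arbitrary normal extension of the function field,
finite or not. The finite case, for normal quasiprojective varieties, is the one known from their work.

The projective case of the theorem has no noetherian counterpart over $\overline{\FF}_p$.
By a result of Wiegand and Krauter \cite{Wiegand; Krauter 1981}, the projective planes
over the fields $\overline{\FF}_p$ are homeomorphic for all primes $p$. Our theorem shows that their
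total separable closures are pairwise non-homeomorphic. So passing to the closure can make the topology more rigid.
Here are two consequences:

\begin{maintheorem}{\bf (See Corollaries \ref{galois} and \ref{commensurable})}
Let $X_0$ and $Y_0$ be as above, and assume that they are normal, with algebraically closed ground fields.
Then the absolute Galois group of the function field of $X_0$ is the group of all homeomorphisms
of $\TSC(X_0)$ over $X_0$. The spaces $\TSC(X_0)$ and $\TSC(Y_0)$ are homeomorphic if and only if
the schemes $X_0$ and $Y_0$ have a common finite covering.
\end{maintheorem}

On a noetherian scheme, the topology and the specialization order determine each other.
The theorems of Artin and Schr\"oer are statements about the order, and for closures
the two structures turn out to be very far apart:

\begin{maintheorem}{\bf (See Theorem \ref{order})}
The total separable closures of all quasiprojective surfaces over all countable fields
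are isomorphic as ordered sets.
\end{maintheorem}

The proof of the main result has three parts. First, homeomorphisms preserve pencils.
The use of topological pencils goes back to \cite{KLOS 2023}, and the geometric input is a
theorem of Bogomolov, Pirutka and Silberstein on disjoint divisors \cite{BPS 2016}.
Second, each single fiber of a pencil is carried to a set defined over some finite covering,
and we show that one covering serves for almost all fibers. This is the central point.
We move fibers back and forth between two pencils, which forces their stabilizers to contain two
subgroups of the Galois group whose product is open.
Third, this makes the ground field of $X_0$ interpretable in the ground field of $Y_0$, and a
theorem of Poizat identifies the two fields. Interpretations of fields were used for
reconstruction problems by Zilber \cite{Zilber 2014} and in \cite{Castle; OGorman 2026}.
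Non-projective varieties over countable fields remain open; see the end of Section \ref{Applications}.

The paper is organized as follows: Section \ref{Levels} fixes notation and collects facts on pencils.
Sections \ref{Pencils} and \ref{Descent} contain the first two parts of the argument, and
the main theorem is proved in Section \ref{Reconstruction}. Section \ref{Applications} gives the applications,
and Section \ref{Order} treats the specialization order.

%===========================================================
\section{Levels and pencils}
\label{Levels}

From now on, a \emph{variety} is an integral separated scheme of finite type over an algebraically closed field.
This is no restriction for the theorems above, since the absolute integral closure does not change if we
pass to a reduced irreducible component of the base-change to the algebraic closure of the ground field.
\emph{Almost all} means all but finitely many. A \emph{Frobenius power} is a map $f\mapsto f^{p^n}$ with $n\in\ZZ$
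in characteristic $p>0$, and the identity in characteristic zero.

Let $X_0$ be a normal variety of dimension $d\geq 2$ over $k$, with function field $K_0$.
Fix a normal algebraic extension $K_0\subset K$, possibly infinite, with $K$ perfect.
We call the normalization $X$ of $X_0$ in $K$ a \emph{Galois tower} over $X_0$.
Perfectness is harmless, because purely inseparable extensions do not affect the topology.
The main example is $X=X_0^+$.

The normalizations $X_\lambda$ of $X_0$ in the finite subextensions $K_\lambda\subset K$ are called \emph{levels}.
The groups $G_\lambda=\Aut(K/K_\lambda)$ act on $X$, and they are precisely the open subgroups of the profinite group $G_0$.
We use the following standard facts (\cite{AC 5-7}, Chapter V, \S2 and \cite{EGA IVc}, \S8):

\begin{itemize}
\item[(L1)] The projection $X\ra X_\lambda$ is closed and surjective, satisfies going-down, and preserves the
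codimension of points. Its fibers are the $G_\lambda$-orbits. The closed points of $X$ have residue field $k$,
and are dense in each locally closed subset.
\item[(L2)] The constructible subsets of $X$ are the preimages of constructible subsets of levels.
We say that such a preimage is \emph{defined over} the level in question.
A closed subset is constructible if and only if its complement is quasicompact.
\item[(L3)] Call the points $x\in X$ of codimension one the \emph{primes} of $X$. Their local rings are valuation rings of $K$.
Each local ring $\O_{X,\xi}$ is the intersection of the $\O_{X,x}$, where $x$ runs over the primes specializing to $\xi$.
\end{itemize}

We write $\bar{x}$ for the closure of a point $x$. A set of primes is called \emph{bounded} if it lies above finitely many prime divisors of $X_0$.
Equivalently, it is contained in a constructible closed subset different from $X$.
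Primes, constructible sets and boundedness thus depend only on the topology of $X$. A priori, the levels do not.

For $f\in K\setminus k$ and $t\in\PP^1(k)$, let $S_t(f)$ be the set of primes at which $f$ takes the value $t$.
It consists of all primes above finitely many prime divisors of any level containing $f$, and is non-empty for almost all $t$.
By going-down, the union
$$
D_t(f)=\bigcup_{x\in S_t(f)}\bar{x}
$$
is a constructible closed set. If $f$ is regular on an open subset $U$ and $t\in k$, then $U\cap D_t(f)$ is the zero locus of $f-t$ in $U$.

A \emph{pencil} is an intermediate field $k\subset F\subset K$ of transcendence degree one that is relatively algebraically closed in $K$.
Each $f\in K\setminus k$ lies in exactly one pencil. A prime is \emph{$F$-vertical} if its valuation is non-trivial on $F$,
and \emph{$F$-horizontal} otherwise. The set of vertical primes is
$$
V_F=\bigcup_{t\in\PP^1(k)}S_t(f),\qquad\text{for any $f\in F\setminus k$.}
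$$
So $x$ is horizontal if and only if $f$ is a unit at $x$ whose residue class is transcendental over $k$.
The set $V_F$ is unbounded. If $f,g$ lie in different pencils $F_1,F_2$, they are algebraically independent,
and on a dense open subset of a level the map $(f,g)$ has fibers of codimension two. Hence
\begin{equation}
\label{bounded}
F_1\neq F_2\quad\Longrightarrow\quad \text{$V_{F_1}\cap V_{F_2}$ is bounded.}
\end{equation}
In particular, an inclusion $V_{F_1}\subset V_{F_2}$ forces $F_1=F_2$.

Suppose $X_\lambda$ is a level with $F\cap K_\lambda\neq k$. The smooth projective curve $B$ with function field $F\cap K_\lambda$
is called the \emph{base curve} of $F$ at this level. For $b\in B(k)$, let $S_b\subset V_F$ be the set of primes
whose valuations induce the place $b$. It is bounded. If the rational map $X\dashrightarrow B$ is defined at a point and sends it to $b$,
this point lies in the closure of a prime from $S_b$.
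We call $b$ \emph{ordinary} if $S_b$ is a single $G_\lambda$-orbit, that is, if exactly one prime divisor of $X_\lambda$ lies over $b$.
Since $F\cap K_\lambda$ is algebraically closed in $K_\lambda$, the generic fiber of $X_\lambda\dashrightarrow B$ is geometrically irreducible.
So almost all $b$ are ordinary (\cite{EGA IVc}, Theorem 9.7.7). Directly from the definition we also see:
\begin{equation}
\label{stable}
\text{each $S_b$ is stable under $\Aut(K/K_0F)$, whatever the level.}
\end{equation}

\begin{lemma}
\label{crossing}
Let $f,g\in K_\lambda$ be algebraically independent over $k$, and regular on a non-empty open subset $U\subset X$ that is defined over $X_\lambda$.
Then there is a closed subset $W\subsetneq\AA^2_k$ with the following property.
For $(t,s)\in k^2\setminus W$, the sets $S_t(f)$ and $S_s(g)$ are non-empty, and for all $x\in S_t(f)$ and $y\in S_s(g)$
there is some $\tau\in G_\lambda$ such that the closures of $x$ and $\tau(y)$ have a common closed point in $U$.
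\end{lemma}

\proof
Let $A_1,A_2$ be the base curves of the two pencils at the level $X_\lambda$, and $U_\lambda\subset X_\lambda$ be the image of $U$.
By normality, $(f,g)$ lifts to a dominant morphism $U_\lambda\ra A_1\times A_2$. The map $A_1\times A_2\ra\PP^1\times\PP^1$ is finite.
So we can choose $W$ such that each $(a_1,a_2)$ over a point of $k^2\setminus W$ lies in the image of $U_\lambda$, with both $a_i$ ordinary.
Suppose $x\in S_{a_1}$ and $y\in S_{a_2}$, and pick a closed point of $U_\lambda$ over $(a_1,a_2)$.
Since the $a_i$ are ordinary, it lies in the images of both $\bar{x}$ and $\bar{y}$. Now use that the fibers of $X\ra X_\lambda$ are $G_\lambda$-orbits.
\qed

\medskip
Next, let $Y$ be another Galois tower, over a normal variety $Y_0$ with ground field $l$, and let
$$
\varphi:X\longrightarrow Y
$$
be a homeomorphism. We write $L$ for the function field of $Y$, and $Y_\mu$, $L_\mu$, $G'_\mu$ for its levels, their function fields and their groups.
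Note that $\dim(Y)=d$.

\begin{lemma}
\label{comparison}
Let $F\subset K$ and $F'\subset L$ be pencils. Suppose some level $X_\lambda$ has infinitely many prime divisors
such that all primes above them belong to $V_F\cap\varphi^{-1}(V_{F'})$. Then $\varphi^{-1}(V_{F'})\subset V_F$.
\end{lemma}

\proof
Enlarging the level, we may assume that $F$ has a base curve $B$ there.
Then $\varphi(S_b)\subset V_{F'}$ for infinitely many $b\in B(k)$.
Suppose that $x$ is $F$-horizontal while $y=\varphi(x)$ is $F'$-vertical. Choose some $g\in F'\setminus l$ that is regular at $y$, say with value $t\in l$.
Let $U$ be a quasicompact open neighborhood of $x$ such that $X\dashrightarrow B$ is defined on $U$ and $g$ is regular on $\varphi(U)$.

Each $F'$-vertical prime whose closure meets $\bar{y}\cap\varphi(U)$ belongs to $S_t(g)$, so these primes form a bounded set.
On the other hand, $x$ is horizontal. By Chevalley's Theorem, applied on a level over which $U$ is defined,
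the image of $\bar{x}\cap U$ contains almost all $b\in B(k)$.
For each such $b$, the set $\bar{x}\cap U$ meets the closure of a prime from $S_b$.
Applying $\varphi$, we get an unbounded set of $F'$-vertical primes whose closures meet $\bar{y}\cap\varphi(U)$, a contradiction.
\qed

%===========================================================
\section{Homeomorphisms preserve pencils}
\label{Pencils}

We keep the homeomorphism $\varphi:X\ra Y$. In this section and the next, we work under one of the following assumptions:
\begin{itemize}
\item[(A)] The field $k$ is uncountable.
\item[(B)] The varieties $X_0$ and $Y_0$ are proper.
\end{itemize}
Both are symmetric in $X$ and $Y$. Indeed, $k$ is uncountable if and only if $X$ has uncountably many constructible closed subsets.

In case (A) we call every pencil \emph{admissible}. In case (B) a pencil $F$ is \emph{admissible} if it has no base points,
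that is, if some $f\in F\setminus k$ defines a morphism $X\ra\PP^1$. By normality, this then holds for all such $f$.
A function $f\in K\setminus k$ is admissible if its pencil is.

We need the following result of Bogomolov, Pirutka and Silberstein (\cite{BPS 2016}, Theorems 1.1 and 1.4),
which extends work of Totaro \cite{Totaro 2000} and Pereira \cite{Pereira 2006}. It holds in all characteristics.

\begin{theorem}
\label{disjoint}
Let $Z$ be a normal variety, and $(D_i)_{i\in I}$ a family of pairwise disjoint connected closed subsets of pure codimension one.
Suppose that $I$ is uncountable, or that $Z$ is proper and $I$ is infinite.
Then there is a non-constant morphism from $Z$ to a curve that is constant on each $D_i$.
\end{theorem}

Disjoint divisors on $Y$ need not be defined over a common level, and their images on a given level need not be disjoint.
In case (A) we overcome this with a variant of the $\Delta$-system lemma from set theory:

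\begin{lemma}
\label{sunflower}
Let $(H_t)_{t\in T}$ be an uncountable family of open normal subgroups in a profinite group.
Then there is an open normal subgroup $H$ and an uncountable subset $T'\subset T$ with $H_sH_t=H$ for all $s\neq t$ in $T'$.
\end{lemma}

\proof
We may assume that all $H_t$ have the same index. Among the open normal subgroups that contain $H_t$ for uncountably many $t$,
choose $H$ of maximal index, and discard all $t$ with $H_t\not\subset H$.
For each $s$ there are finitely many normal subgroups between $H_s$ and $H$. Each of them, except $H$, contains $H_t$ for only countably many $t$.
Thus $H_sH_t=H$ for all $t$ outside a countable set. So a maximal subset $T'$ with the stated pairwise property is uncountable.
\qed

\begin{proposition}
\label{pencils}
For each admissible pencil $F\subset K$ there is a unique admissible pencil $F'\subset L$ with $\varphi(V_F)=V_{F'}$.
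\end{proposition}

\proof
Fix $f\in F\setminus k$. We first construct an admissible $F'$ with $\varphi^{-1}(V_{F'})\subset V_F$ in case (A),
and with $\varphi(V_F)\subset V_{F'}$ in case (B).

\medskip
{\bf Case (A).}
Let $U\subset X$ be a non-empty quasicompact open subset on which $f$ is regular, and $Y_\mu$ a level over which $U'=\varphi(U)$ is defined.
The sets
$$
E_t=\varphi(U\cap D_t(f)),\qquad t\in k
$$
are pairwise disjoint, constructible, and closed in $U'$. We only consider those $t$ with $E_t$ non-empty, which are almost all.
Choose open normal subgroups $H_t\subset G'_\mu$ stabilizing $E_t$. Lemma \ref{sunflower} gives an uncountable set $T'$ and a subgroup $H=G'_\nu$.

The images of the $E_t$, $t\in T'$ on the level $Y_\nu$ are pairwise disjoint.
Otherwise $h(E_s)$ meets $E_t$ for some $s\neq t$ and $h\in H$. Writing $h=h_th_s$ with $h_t\in H_t$ and $h_s\in H_s$, we would find that $E_s$ meets $E_t$.
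These images are closed of pure codimension one in the image of $U'$, which is a normal variety.
Applying Theorem \ref{disjoint} to their connected components, we obtain a pencil $F'$ for which all primes in the $E_t$, $t\in T'$ are vertical.
Now Lemma \ref{comparison} gives $\varphi^{-1}(V_{F'})\subset V_F$.

\medskip
{\bf Case (B).}
Here $f:X\ra\PP^1$ is a closed morphism. So the closure of a prime $x$ is disjoint from $D=f^{-1}(0)$ if and only if $x\in V_F\setminus S_0(f)$.
Let $Y_\mu$ be a level over which $\varphi(D)$ is defined, and $\mathscr{P}$ the set of prime divisors of $Y_\mu$ that are disjoint from the image of $\varphi(D)$.
The primes above the members of $\mathscr{P}$ form the unbounded set $\varphi(V_F\setminus S_0(f))$. Hence $\mathscr{P}$ is infinite.

Each $Z\in\mathscr{P}$ meets only finitely many $Z'\in\mathscr{P}$. To see this, note that the primes above $Z$
are contained in $\Sigma=\bigcup_{t\in T}\varphi(S_t(f))$ for some finite set $T\subset\PP^1(k)$.
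If $Z'$ meets $Z$, then by going-down there are primes $y$ and $y'$ above $Z$ and $Z'$ whose closures meet.
The function $f$ is constant on the closures of $\varphi^{-1}(y)$ and $\varphi^{-1}(y')$, necessarily with the same value.
So $y'$ lies in the bounded set $\Sigma$, which leaves finitely many choices for $Z'$.

Consequently $\mathscr{P}$ contains infinitely many pairwise disjoint members. By Theorem \ref{disjoint},
they are contracted by a non-constant morphism from $Y_\mu$ to a curve, which defines an admissible pencil $F'$.
Lemma \ref{comparison}, applied to $\varphi^{-1}$, gives $\varphi(V_F)\subset V_{F'}$.

\medskip
In both cases we now apply the same construction to $\varphi^{-1}$ and $F'$, and get a pencil $F''\subset K$.
The three sets $V_F$, $\varphi^{-1}(V_{F'})$, $V_{F''}$ form an ascending or a descending chain.
By \eqref{bounded} we have $F=F''$, so the three sets coincide. Uniqueness also follows from \eqref{bounded}.
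\qed

\medskip
In the proper case, connectedness of fibers gives a bit more:

\begin{lemma}
\label{saturated}
In case (B), let $F$ be an admissible pencil and $f\in F\setminus k$. Then each $\varphi(S_t(f))$ is stable under $\Aut(L/L_0F')$.
\end{lemma}

\proof
Let $Y_\nu$ be a level over which $E=\varphi(f^{-1}(t))$ is defined, and at which $F'$ has a base curve $B$.
The proper morphism $Y_\nu\ra B$ is its own Stein factorization, so its fibers are connected unions of prime divisors.
An $F$-vertical prime whose closure meets $f^{-1}(t)$ lies in $f^{-1}(t)$. By Proposition \ref{pencils},
the same holds for $F'$-vertical primes and $E$. Therefore the image of $E$ in $Y_\nu$ is a union of entire fibers.
Thus $\varphi(S_t(f))$ is a union of sets $S_b$, and \eqref{stable} applies.
\qed

%===========================================================
\section{Descent to a finite level}
\label{Descent}

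Each $\varphi(S_t(f))$ is the set of primes in a constructible closed subset of $Y$, so its stabilizer in $G'_0$ is open.
We now show that these stabilizers cannot shrink as $t$ varies.

\begin{theorem}
\label{uniform}
Let $f,g\in K$ be algebraically independent admissible functions. Then there is a level $Y_\mu$ such that
$\varphi(S_t(f))$ is $G'_\mu$-stable for almost all $t\in k$.
\end{theorem}

\proof
Let $F_1,F_2$ be the pencils containing $f,g$. The corresponding pencils $F_1',F_2'\subset L$ are different, by Proposition \ref{pencils} and \eqref{bounded}.
Choose $U$ and $W$ as in Lemma \ref{crossing}, and some $c\in k^\times$ such that the line $s=ct$ is not contained in $W$.
In case (A), choose a second such scalar $c'$, for which $q=c/c'$ is not a root of unity.

\medskip
{\bf Step 1:} \emph{Moving fibers between the two pencils.}
Let $\Delta_c\subset U$ be the zero locus of $g-cf$, which is a constructible set. For almost all $t\in k$ we have
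\begin{equation}
\label{transport}
\begin{split}
S_{ct}(g)&=\{x\in V_{F_2}\mid \text{$\bar{x}$ meets $D_t(f)\cap\Delta_c$}\},\\
S_t(f)&=\{x\in V_{F_1}\mid \text{$\bar{x}$ meets $D_{ct}(g)\cap\Delta_c$}\}.
\end{split}
\end{equation}
Indeed, the inclusions ``$\subset$'' follow from Lemma \ref{crossing} as soon as $(t,ct)\notin W$.
The reverse inclusions hold because $g$, respectively $f$, is constant on $\bar{x}\cap U$.

Choose a level $Y_{\mu_0}$ at which $F_1'$ and $F_2'$ have base curves, and over which $\varphi(\Delta_c)$, and in case (A) also $\varphi(\Delta_{c'})$, is defined.
The group $H=G'_{\mu_0}$ stabilizes these sets. It also stabilizes the fields $F_i'$, and hence the sets $V_{F_i'}=\varphi(V_{F_i})$.
Let $H_t\subset H$ be the stabilizer of $\varphi(S_t(f))$, which is an open subgroup.
The formulas \eqref{transport} are purely topological. Transferring them to $Y$, we see that for almost all $t$,
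\begin{equation}
\label{same stabilizer}
\text{$H_t$ is also the stabilizer of $\varphi(S_{ct}(g))$ in $H$.}
\end{equation}

\medskip
{\bf Step 2:} \emph{For almost all $t$, the group $H_t$ contains the two subgroups}
$$
N_i=H\cap\Aut(L/F_i'),\qquad i=1,2.
$$
In case (B) this follows from Lemma \ref{saturated} and \eqref{same stabilizer}. Suppose we are in case (A).
Using \eqref{same stabilizer} for both $c$ and $c'$, we find a finite set $\Sigma\subset k$ containing zero such that for all $t\notin\Sigma$
we have $H_t=H_{qt}$, statement \eqref{same stabilizer} holds, and $S_t(f)$ and $S_{ct}(g)$ are non-empty.
Since $q$ has infinite order, there are only finitely many $t$ for which both sets
$$
\{q^nt\mid n\geq 0\}\qquad\text{and}\qquad\{q^nt\mid n<0\}
$$
meet $\Sigma$. For every other $t$, we obtain infinitely many $t'\notin\Sigma$ with $H_{t'}=H_t$.

Write $H_t=G'_\nu$ with $L_{\mu_0}\subset L_\nu$. The $\varphi(S_{t'}(f))$ are pairwise disjoint $G'_\nu$-stable subsets of $V_{F_1'}$.
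Only finitely many prime divisors of $Y_\nu$ lie over non-ordinary points of the base curve of $F_1'$ at this level.
So for almost all of our $t'$, the set $\varphi(S_{t'}(f))$ is a union of sets $S_b$.
By \eqref{stable} it is $N_1$-stable, whence $N_1\subset H_{t'}=H_t$.
The same argument, applied to the sets $\varphi(S_{ct'}(g))\subset V_{F_2'}$, gives $N_2\subset H_t$.

\medskip
{\bf Step 3:} \emph{The product $N_1N_2$ contains an open subgroup of $H$.}
The field $F_i'$ is normal over $M_i=F_i'\cap L_{\mu_0}$. The fields $F_1'$ and $F_2'$ are algebraically independent over the
algebraically closed field $l$, hence linearly disjoint. So restriction gives a continuous homomorphism
$$
H\longrightarrow \Aut(F_1'F_2'/M_1M_2)=\Aut(F_1'/M_1)\times\Aut(F_2'/M_2).
$$
The fixed field of its image is purely inseparable over $F_1'F_2'\cap L_{\mu_0}$.
This intersection is finite over $M_1M_2$, because it is algebraic and $L_{\mu_0}$ is finitely generated over $l$.
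Thus the image is open, and contains a product $U_1\times U_2$ of open subgroups.
An element of $H$ mapping to $(u_1,u_2)\in U_1\times U_2$ is the product of an element mapping to $(1,u_2)$, which lies in $N_1$,
and an element mapping to $(u_1,1)$, which lies in $N_2$. This finishes Step 3.

\medskip
By Steps 2 and 3, almost all $H_t$ contain one fixed open subgroup.
\qed

\begin{corollary}
\label{beta}
Let $f$ be as in Theorem \ref{uniform}, with pencil $F$. Then there is a base curve $B$ of $F'$, a cofinite set $B^\circ\subset B(l)$ of ordinary points,
a cofinite set $k^\circ\subset k$, and a surjection $\beta:B^\circ\ra k^\circ$ with finite fibers such that
$$
\varphi(S_t(f))=\bigcup_{\beta(b)=t}S_b\qquad\text{for all $t\in k^\circ$.}
$$
Moreover, there is a non-empty quasicompact open subset $U\subset X$ such that $f$ is regular on $U$, the rational map $\pi:Y\dashrightarrow B$ is defined on $\varphi(U)$, and
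$$
f(P)=\beta(\pi(\varphi(P)))\qquad\text{for all closed points $P\in U$.}
$$
\end{corollary}

\proof
Take a level $Y_\mu$ as in the theorem, large enough that $F'$ has a base curve $B$.
For almost all $t$, the set $\varphi(S_t(f))$ is non-empty, $G'_\mu$-stable, and lies over ordinary points. It is then a finite union of sets $S_b$.
This defines $k^\circ$, $B^\circ$ and $\beta$. The remaining $t\in\PP^1(k)$ account for a bounded subset of $V_{F'}=\varphi(V_F)$, so $B^\circ$ is cofinite.

Choose $U$ disjoint from the $D_t(f)$ with $t\notin k^\circ$, and so small that $f$ is regular on $U$ and $\pi$ is defined on $\varphi(U)$.
A closed point $P\in U$ with $f(P)=t$ lies in the closure of some $x\in S_t(f)$.
Then $\varphi(x)\in S_b$ for some $b$ with $\beta(b)=t$, and $\pi(\varphi(P))=b$.
\qed

%===========================================================
\section{Reconstruction}
\label{Reconstruction}

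We come to the main result of this paper:

\begin{theorem}
\label{main}
Let $X$ and $Y$ be Galois towers over normal varieties $X_0$ and $Y_0$ of dimension at least two. Suppose one of the following holds:
\begin{itemize}
\item[(A)] The ground field of $X_0$ is uncountable.
\item[(B$^+$)] The variety $X_0$ is projective, $X=X_0^+$, and $Y_0$ is proper.
\end{itemize}
Then every homeomorphism $\varphi:X\ra Y$ is induced by an isomorphism of schemes, which is unique up to Frobenius powers.
The resulting isomorphism of function fields identifies the two ground fields.
\end{theorem}

The proof requires some preparation, for which we assume (A) or (B$^+$).
In the second case, the closure has many more pencils without base points than the variety $X_0$, which may have none:

\begin{lemma}
\label{supply}
The field $K$ is generated over $k$ by admissible functions. Moreover, there are algebraically independent $u,v\in K$ such that
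$u$, $v$, $u+v$ and $uv$ are admissible.
\end{lemma}

\proof
This is trivial in case (A), so suppose (B$^+$). Since $X$ is normal and $K$ is algebraically closed,
any dominant morphism from $X$ to a variety $Z$ lifts along any finite surjection $Z'\ra Z$ of varieties.
We shall use the finite surjections $(\PP^1)^n\ra\PP^n$ that send a tuple of points to the binary form with these roots.

Embed a given level $X_\lambda$ into $\PP^n$, and lift $X\ra X_\lambda$ to an irreducible component of the preimage in $(\PP^1)^n$ that surjects onto $X_\lambda$.
This gives morphisms $t_1,\ldots,t_n:X\ra\PP^1$. For a suitable coordinate on $\PP^1$, none of them is identically $\infty$,
so each is admissible or lies in $k$. The field $K_\lambda$ is generated by the elementary symmetric functions in the $t_i$. This proves the first assertion.

A finite surjection $X_0\ra\PP^d$ lifts to a surjection $X\ra(\PP^1)^d$. Composing with a projection to $(\PP^1)^2$ and with $(\PP^1)^2\ra\PP^2$,
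we get a surjection $X\ra\PP^2$. Let $Z\subset(\PP^1)^4$ be the closure of the set of all $(a,b,a+b,ab)$ with $a,b\in k$.
This projective surface is finite over $\PP^2$, so there is a surjection $X\ra Z$. Its four coordinates are the desired functions.
\qed

\medskip
The functions $u,v,u+v$ lie in three different pencils. So for any two admissible functions there is a third that is algebraically independent of each of them.
In particular, Corollary \ref{beta} applies to every admissible function.

We also need Poizat's theorem that an infinite field interpretable in an algebraically closed field $l$ is definably isomorphic to $l$
(\cite{Poizat 2001}, Theorem 4.15, combined with elimination of imaginaries \cite{Poizat 1983}). In geometric terms it reads as follows:

\begin{theorem}
\label{poizat}
Let $\Omega$ be a constructible set over an algebraically closed field $l$, and $\beta:\Omega\ra k$ a surjection onto an infinite field.
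Suppose the preimages of the diagonal and of the graphs of addition and multiplication are constructible.
Then there is a field isomorphism $\sigma:k\ra l$ such that $\sigma\circ\beta$ has constructible graph.
\end{theorem}

Recall that a map with constructible graph from an integral curve to $l$ agrees, outside a finite set, with an element of the perfect closure of the function field.

\begin{proposition}
\label{field}
There is a field isomorphism $\sigma:k\ra l$ and a field homomorphism $\theta:K\ra L$ extending it, such that for each $f\in K$ we have
\begin{equation}
\label{values}
(\theta f)(\varphi(P))=\sigma(f(P))
\end{equation}
for all closed points $P$ in some non-empty open subset of $X$.
\end{proposition}

\proof
For each admissible $f$, fix $B_f$, $\pi_f$ and $\beta_f$ as in Corollary \ref{beta}. By adding finitely many isolated points to $B_f^\circ$,
extend $\beta_f$ to a surjection $\beta_f:\Omega_f\ra k$ with finite fibers. Call a subset of $k^n$ \emph{$(f_1,\ldots,f_n)$-definable} if its preimage in
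$\Omega_{f_1}\times\ldots\times\Omega_{f_n}$ is constructible over $l$. By Chevalley's Theorem and the surjectivity of the $\beta_f$,
this notion is compatible with projections and with composition of relations.

\medskip
{\bf Step 1:} \emph{Let $f,g$ be admissible and algebraically independent. Then almost all lines $\Lambda\subset k^2$ that are not parallel to an axis are $(f,g)$-definable.}
Choose an open subset $U$ as in Corollary \ref{beta} that serves for both $f$ and $g$. We claim that there is a closed subset $W\subsetneq\AA^2_k$ such that
each $(a,b)\in B_f^\circ\times B_g^\circ$ with $(\beta_f(a),\beta_g(b))\notin W$ has the form
$$
(a,b)=\bigl(\pi_f(\varphi(P)),\pi_g(\varphi(P))\bigr)
$$
for some closed point $P\in U$.

To see this, let $h_1,\ldots,h_r$ be non-constant generators for the function field of $B_f$.
For almost all $a$ we have $S_a=\bigcap_i S_{h_i(a)}(h_i)$. Each $h_i$ is admissible, and algebraically independent of the non-constant functions on $B_g$.
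So Theorem \ref{uniform}, applied to $\varphi^{-1}$, gives a level $X_\lambda$ such that $\varphi^{-1}(S_a)$ is $G_\lambda$-stable for almost all $a\in B_f^\circ$.
Enlarging the level, we may assume that the same holds for almost all $b\in B_g^\circ$, that $f,g\in K_\lambda$, and that $U$ is defined over $X_\lambda$.
Take $W$ from Lemma \ref{crossing}, and add the finitely many lines parallel to the axes that come from the exceptional $a$ and $b$.
Given $(a,b)$ as in the claim, choose primes $x\in\varphi^{-1}(S_a)$ and $y\in\varphi^{-1}(S_b)$.
The lemma yields a closed point $P\in U$ in the closures of $x$ and $\tau(y)$, for some $\tau\in G_\lambda$.
Since $\tau(y)\in\varphi^{-1}(S_b)$, this point is as claimed.

Now suppose $\Lambda\not\subset W$. The locus in $U$ where $(f,g)$ takes values in $\Lambda$ is constructible.
So its image under $\varphi$ is defined over some level of $Y$, and its further image in $B_f\times B_g$ is constructible.
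The closed points of this last set lie in the preimage of $\Lambda$. By the claim they exhaust this preimage up to finitely many points,
because $\Lambda\cap W$ is finite and the maps $\beta_f,\beta_g$ have finite fibers. Thus $\Lambda$ is $(f,g)$-definable.

\medskip
{\bf Step 2:} \emph{The graph of each affine bijection $\alpha:k\ra k$ is $(f,g)$-definable, for arbitrary admissible $f,g$.}
Choose an admissible $h$ that is algebraically independent of each of $f$ and $g$. By Step 1, we can factor $\alpha=\alpha_2\circ\alpha_1$
into affine bijections such that $\alpha_1$ is $(f,h)$-definable and $\alpha_2$ is $(h,g)$-definable. This proves the assertion.

Taking $\alpha=\operatorname{id}$, we infer that definability of a subset of $k^n$ does not depend on the chosen admissible functions,
and we simply speak of \emph{definable} sets. In particular, the diagonal is definable.
Hence the image in $k^n$ of any constructible subset of $\Omega_{f_1}\times\ldots\times\Omega_{f_n}$ is definable.

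\medskip
{\bf Step 3:} \emph{Addition and multiplication are definable.}
Take $u,v$ from Lemma \ref{supply}, and an open subset $U$ as in Corollary \ref{beta} that serves for $u$, $v$, $u+v$ and $uv$.
The image of $\varphi(U)$ in the product of the four base curves is constructible. By Step 2, the image of the closed points of $U$ in $k^4$ is definable.
This image is
$$
\{(a,b,a+b,ab)\mid (a,b)\in\Theta\},
$$
where $\Theta\subset k^2$ contains a dense open subset. Finitely many additive translates of $\Theta$ cover $k^2$,
and finitely many multiplicative translates cover $(k^\times)^2$. Since all maps $t\mapsto t+c$ and $t\mapsto ct$ are definable,
so are the full graphs of addition and multiplication.

\medskip
{\bf Step 4:} \emph{Construction of $\sigma$ and $\theta$.}
Theorem \ref{poizat} gives an isomorphism $\sigma:k\ra l$ such that $\sigma\circ\beta_u$ has constructible graph.
By Step 2, the same holds for $\sigma\circ\beta_f$, for every admissible $f$. So $\sigma\circ\beta_f$ agrees outside a finite set with an element $\theta f$
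in the perfect closure of the function field of $B_f$. This element lies in $L$, and satisfies \eqref{values} by Corollary \ref{beta}.

For any $f\in K$ there is at most one $\theta f\in L$ satisfying \eqref{values}. The $f$ for which it exists form a subfield containing $k$,
and $\theta$ is a homomorphism on this subfield. By Lemma \ref{supply}, the subfield is all of $K$.
\qed

\begin{lemma}
\label{frobenius}
Let $\rho$ be an automorphism of $k$, and $f,f'\in K$ with $f\notin k$. Suppose $f'(P)=\rho(f(P))$ for all closed points $P$ in a non-empty open subset.
Then $\rho$ is a Frobenius power, and $f'$ is the same Frobenius power of $f$.
\end{lemma}

\proof
Up to finitely many points, the graph of $\rho$ is the image of a morphism $(f,f')$ on an open subset of a level, hence constructible.
So outside a finite set, $\rho$ is a rational function followed by a Frobenius power. As $\rho$ is injective, the rational function can be taken of degree one.
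It is additive and multiplicative by Zariski density, so it is the identity. The assertion follows.
\qed

\medskip
\emph{Proof of Theorem \ref{main}.}
Let $\sigma$ and $\theta$ be as in Proposition \ref{field}.

\medskip
{\bf Step 1:} \emph{The map $\theta$ is bijective.}
In case (B$^+$), the subfield $\theta(K)\subset L$ is algebraically closed and has transcendence degree $d$ over $l$, so it equals $L$.
In case (A), we can also apply Proposition \ref{field} to $\varphi^{-1}$, and get $\sigma':l\ra k$ and $\theta':L\ra K$.
For each $g\in L$, the value of $\theta\theta'(g)$ at a general closed point $Q\in Y$ is $\sigma\sigma'(g(Q))$.
By Lemma \ref{frobenius}, the map $\theta\theta'$ is a Frobenius power. Since $L$ is perfect, $\theta$ is surjective.

\medskip
{\bf Step 2:} \emph{We have $\varphi(V_F)=V_{\theta(F)}$ for every pencil $F\subset K$, admissible or not.}
Fix $f\in F\setminus k$, and a non-empty quasicompact open subset $U$ such that $f$ is regular on $U$, the function $\theta f$ is regular on $\varphi(U)$, and \eqref{values} holds on $U$.
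For almost all $t\in k$ we have $S_t(f)\subset U$, and then $D_t(f)$ is the closure of the set of closed points $P\in U$ with $f(P)=t$.
The same holds for $\theta f$. Thus
$$
\varphi(S_t(f))=S_{\sigma(t)}(\theta f)
$$
for almost all $t$. The assertion follows from Lemma \ref{comparison}, applied to both $\varphi$ and $\varphi^{-1}$.

\medskip
{\bf Step 3:} \emph{For each prime $x\in X$ we have $\theta(\O_{X,x})=\O_{Y,\varphi(x)}$.}
Let $v$ and $w$ be the valuations on $K$ belonging to $\O_{X,x}$ and $\theta^{-1}(\O_{Y,\varphi(x)})$. Both are trivial on $k$.
By Step 2, they have the same set $T$ of units whose residue class is transcendental over $k$. Since $d\geq 2$, there is some $h\in T$.

Suppose $f\neq 0$ and $v(f)>0$. Then $h+f\in T$, which gives $w(f)\geq 0$. Assume $w(f)=0$.
The elements $hf$ and $(h+1)f$ are $w$-units, but they are not in $T$, because $v$ is positive on them.
So their residue classes for $w$ lie in $k^\times$, and hence so does the residue class of their quotient $1+1/h$. This contradicts $h\in T$.
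Thus $w(f)>0$. By symmetry the two valuation rings have the same maximal ideal, so they are equal.

\medskip
{\bf Step 4:} \emph{Conclusion.}
The map $\varphi$ preserves primes and specializations. By (L3) and Step 3, we get $\theta(\O_{X,\xi})=\O_{Y,\varphi(\xi)}$ for all points $\xi\in X$.
The sections of the structure sheaf over a non-empty open subset are the intersection of the local rings at its points.
Hence $\varphi$ and $\theta^{-1}$ define an isomorphism of schemes $X\ra Y$.

For uniqueness, consider an automorphism of $X$ that fixes all points, and the induced automorphism $\vartheta$ of $K$.
An element $f\in K$ lies in $k$ if and only if the subfield generated by $f$ is contained in $\O_{X,x}$ for all primes $x$.
Indeed, for $f\notin k$ there is some $t$ algebraic over the prime field with $S_t(f)$ non-empty.
So $\vartheta$ restricts to an automorphism $\rho$ of $k$. As $\vartheta$ preserves all local rings, we have $(\vartheta f)(P)=\rho(f(P))$
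at each closed point where $f$ is regular. By Lemma \ref{frobenius}, $\vartheta$ is a Frobenius power.
\qed

%===========================================================
\section{Application to Galois groups and finite coverings}
\label{Applications}

We first describe the Galois group in purely topological terms:

\begin{corollary}
\label{galois}
Let $X$ be a Galois tower over a normal variety $X_0$ of dimension at least two. Suppose that the ground field is uncountable,
or that $X_0$ is projective and $X=X_0^+$. Then $G_0=\Aut(K/K_0)$ maps bijectively onto the group of homeomorphisms of $X$ that commute with the projection to $X_0$.
\end{corollary}

\proof
An element of $G_0$ that acts trivially on the space $X$ is a Frobenius power fixing $k$, hence is trivial.
Now let $\varphi$ be a homeomorphism over $X_0$. It is induced by an automorphism $\theta$ of $K$ satisfying \eqref{values}.
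For $f\in K_0$ we have $f(P)=f(\varphi(P))$, so $(\theta f)(Q)=\sigma(f(Q))$ for general closed points $Q$.
By Lemma \ref{frobenius}, $\theta$ agrees on $K_0$ with a Frobenius power. Composing with the inverse power, we get an element of $G_0$ that induces $\varphi$.
\qed

\begin{corollary}
\label{commensurable}
Let $X_0$ and $Y_0$ be normal varieties of dimension at least two. Suppose that both are projective, or that the ground field of $X_0$ is uncountable.
Then $\TSC(X_0)$ and $\TSC(Y_0)$ are homeomorphic if and only if some integral scheme is finite and surjective over both $X_0$ and $Y_0$.
In this case the two ground fields are isomorphic.
\end{corollary}

\proof
A finite covering has the same absolute integral closure, so the condition is sufficient.
Conversely, Theorem \ref{main} allows us to identify $X=X_0^+$ with $Y_0^+$, and $k$ with $l$.
The subfields $K_0,L_0\subset K$ are finitely generated over $k$, and $K$ is algebraic over each. So $K_1=K_0L_0$ is finite over both.
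The normalizations of $X_0$ and of $Y_0$ in $K_1$ coincide: each is the quotient space $X/\Aut(K/K_1)$, with local rings $\O_{X,\xi}\cap K_1$.
\qed

\medskip
The assumption $d\geq 2$ cannot be dropped. On the closure of a curve $X_0$, one may apply a Galois automorphism to one closed fiber of $X_0^+\ra X_0$
and the identity everywhere else. This is a homeomorphism, and by the argument for Lemma \ref{frobenius} it is not induced by an automorphism unless it is trivial.

We do not know whether Theorem \ref{main} holds for non-projective varieties over countable fields.
Theorem \ref{disjoint} fails for countable families on affine varieties (\cite{BPS 2016}, Theorem 1.2).
Wiegand's homeomorphisms between affine surfaces over finite fields \cite{Wiegand 1978} suggest that affine surfaces over $\overline{\FF}_p$ may be true exceptions.

%===========================================================
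\section{The specialization order on surfaces}
\label{Order}

Our arguments used constructible sets at every stage. We now show that the specialization order alone would not have sufficed.
Let $X_0$ be a surface and $X=X_0^+$. The order on $X$ is described by the bipartite graph $\Gamma$ whose vertices are the closed points and the primes,
and whose edges are the specializations.

\begin{theorem}
\label{order}
Suppose the surface $X_0$ is quasiprojective and the ground field is countable. Then $\Gamma$ is a forest with $2^{\aleph_0}$ connected components,
in which every vertex has $2^{\aleph_0}$ neighbors. In particular, the ordered set $X$ depends, up to isomorphism, neither on $X_0$ nor on the ground field.
\end{theorem}

\proof
The last assertion follows from the first. We may assume that $X_0$ is normal.
The points of $X$ are determined by their local rings inside the countable field $K$, so there are at most $2^{\aleph_0}$ of them.

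\medskip
{\bf Step 1:} \emph{There are no cycles.}
This is essentially Artin's result on polygons (\cite{Artin 1971}, 1.7). We recall the short argument, which uses
a trick of Hochster and Huneke (\cite{Hochster; Huneke 1992}, 9.2); compare Datta \cite{Datta 2012}.
Suppose $P_1,x_1,P_2,\ldots,P_n,x_n$ is a cycle, with $P_1,P_2\in\bar{x}_1$. Choose an affine open subset $\Spec(R)\subset X$ containing all $P_i$.
Let $\mathfrak{p}\subset R$ be the prime ideal of $x_1$, and $\mathfrak{a}$ the ideal of the connected closed set given by $\bar{x}_2\cup\ldots\cup\bar{x}_n$.
The ring $R/(\mathfrak{a}+\mathfrak{p})$ is zero-dimensional, so it contains an idempotent with different values at $P_1$ and $P_2$.
Lift it to $e\in R$, and write $e^2-e=a+b$ with $a\in\mathfrak{a}$ and $b\in\mathfrak{p}$. Choose $u\in R$ with $u^2-u=a$.
Modulo $\mathfrak{a}$ the element $u$ is idempotent, so $u(P_1)=u(P_2)$. Modulo $\mathfrak{p}$ it equals $e$ or $1-e$, a contradiction.

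\medskip
{\bf Step 2:} \emph{Each vertex has $2^{\aleph_0}$ neighbors.}
The closure of a prime is the absolute integral closure of a curve. Its fiber over a closed point of this curve is a non-empty profinite set without isolated points,
because every place splits in some finite extension. So it has $2^{\aleph_0}$ elements.

Now let $P\in X$ be a closed point. The primes specializing to $P$ that lie above a fixed curve through the image of $P$ in $X_0$ form a non-empty profinite set.
To see that it has no isolated points, consider a level $X_\lambda$ and a prime divisor $C$ through the image $P_\lambda$ of $P$.
Choose another prime divisor $C'$ through $P_\lambda$, and elements $a,b\in\O_{X_\lambda,P_\lambda}$ such that $a$ vanishes on $C'$ but not on $C$,
while $b$ vanishes on $C$, and to order exactly one on $C'$.
The polynomial $T^2+aT+b$ defines a Galois extension of degree two that is totally ramified along $C'$.
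So on the resulting level there is just one point above $P_\lambda$. The divisor $C$ splits into two prime divisors.
Both pass through this point, and by going-down both lift to primes specializing to $P$.

\medskip
{\bf Step 3:} \emph{There are $2^{\aleph_0}$ components.}
Enumerate the non-generic points $\xi_1,\xi_2,\ldots$ of $X_0$. We choose $a_n\in K_0$ and $u_n\in K$ with $u_n^2-u_n=a_n$, by induction on $n$.
Pick an affine open subset containing $\xi_1,\ldots,\xi_n$, and in it a prime divisor $Z_n$ that contains none of these points, and along which $K_0(u_1,\ldots,u_{n-1})$ is unramified.
By prime avoidance, there is some $a_n$ that is regular and vanishes at $\xi_1,\ldots,\xi_n$, and has a simple pole along $Z_n$.
Then $K_0(u_n)$ is a separable quadratic extension ramified along $Z_n$. So these extensions are linearly disjoint,
and for each set of indices there is an element of $G_0$ that replaces $u_n$ by $1-u_n$ for precisely these indices.

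For each vertex $\xi$ of $\Gamma$ and almost all $n$, the function $u_n$ is regular at $\xi$ with value $0$ or $1$.
This assigns to $\xi$ a sequence of zeros and ones, well-defined up to finitely many terms. Its class is constant along the edges of $\Gamma$.
Using the action of $G_0$, we see that all $2^{\aleph_0}$ classes occur.
\qed

\medskip
For example, the total separable closures of the projective planes over $\overline{\QQ}$, $\overline{\FF}_2$ and $\overline{\FF}_3$
are isomorphic as ordered sets, whereas by Theorem \ref{main} no two of them are homeomorphic.

%===========================================================

\end{document}
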